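\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathbb L}
\newcommand{\BB}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\tB}{\widetilde B}
\newcommand{\hS}{\widehat S}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dKY}{d_{\mathrm{KY}}}

\title{\bf The Kaplan--Yorke and Pesin formulas on the random attractor of the 2D Navier--Stokes equations driven by degenerate white or fractional noises}
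\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the sample measures on the random attractor of the Navier--Stokes equations on the two-dimensional torus. The viscosity and the smooth deterministic force are arbitrary. The additive noise is white, or fractional with any Hurst parameter, and may act on only four Fourier modes. We prove that the entropy equals the sum of the positive Lyapunov exponents. We also prove that, unless the top exponent is zero, the sample measures are exact dimensional and their dimension is given by the Kaplan--Yorke formula. Ledrappier and Young obtained these identities for random diffeomorphisms of compact manifolds; for the Navier--Stokes equations the known results were upper bounds. Our starting point is a method for constructing random attractors in which compactness of the solution operator replaces higher order estimates. Applied to the normalized difference of two solutions, it turns a qualitative H\"ormander property of the two-point motion into the quantitative estimate that the lower bound on the dimension requires.
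\end{abstract}

\noindent{\it Keywords:} Navier--Stokes equations, Random attractor, Kaplan--Yorke conjecture, Entropy formula, Fractional noise

\noindent{\it Mathematics Subject Classification (2020):} 37L30, 37L55, 37H15, 60H15, 35Q30.

\section{Introduction}

Let $\mathbb T^2=\R^2/2\pi\Z^2$. We consider the stochastic Navier--Stokes equations for the mean-zero vorticity $u$ of a fluid on $\mathbb T^2$:
\begin{equation}\label{NS}
du+\big(-\nu\Delta u+B(u,u)\big)dt=f\,dt+G\,dW,\qquad B(u,v)=\nabla^\perp\Delta^{-1}u\cdot\nabla v .
\end{equation}
Here $\nu>0$, the force $f$ is smooth, time independent and of mean zero, and $G$ is a linear map from $\R^d$ to the smooth mean-zero functions. The process $W$ is a $d$-dimensional fractional Brownian motion with Hurst parameter $H\in(0,1)$, so $H=\frac12$ gives white noise. Put $\tB(u,v)=B(u,v)+B(v,u)$. Our only non-degeneracy assumption is the following.
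\begin{itemize}
\item[(S)] The smallest linear space that contains $G(\R^d)$ and is closed under $\tB$ contains all mean-zero trigonometric polynomials.
\end{itemize}
By \cite[Section 4]{HM1}, (S) holds if the sines and cosines of a set of wave vectors are forced, where the set generates $\Z^2$ and contains two vectors of different lengths. An example is
\begin{equation}\label{four}
GW=\sigma\big(W_1\sin x_1+W_2\cos x_1+W_3\sin(x_1+x_2)+W_4\cos(x_1+x_2)\big),\qquad\sigma>0 .
\end{equation}

For a fixed noise path $\omega$, solutions started in the remote past accumulate on a compact random attractor $\mathcal A(\omega)$. A stationary solution, conditioned on $\omega$, is distributed according to a \emph{sample measure} $\mu_\omega$ on $\mathcal A(\omega)$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be its Lyapunov exponents, and set
\begin{equation}\label{KY}
\Lambda_m=\lambda_1+\dots+\lambda_m,\qquad k=\max\{m\ge0:\Lambda_m\ge0\},\qquad \dKY=k+\frac{\Lambda_k}{|\lambda_{k+1}|}.
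\end{equation}
The dynamical systems approach to turbulence \cite{ER} makes two predictions for the physically relevant measure. Its entropy should be $\sum_i\lambda_i^+$, which is Pesin's formula. Its dimension should be $\dKY$, which is the conjecture of Kaplan and Yorke \cite{KY,FKYY}. Ledrappier and Young \cite{LY1,LY2} proved both for sufficiently non-degenerate compositions of independent random diffeomorphisms of a compact manifold. Theirs is the closest earlier work.

In infinite dimensions, Lyapunov exponents are known to give upper bounds. See Constantin and Foias \cite{CF} for the Navier--Stokes attractor, Thieullen \cite{Th} for entropy, and Debussche \cite{D} for random invariant sets. Li and Shu \cite{LS} and Blumenthal and Young \cite{BY} related the entropy formula to the SRB property, which does not decide whether a given equation has either. For \eqref{NS} with degenerate white noise, the one-point motion is well understood through the work of Mattingly and Pardoux \cite{MP} and of Hairer and Mattingly \cite{HM1,HM2}. Bedrossian and Punshon-Smith \cite{BP} proved that $\lambda_1>0$ for Galerkin truncations at small viscosity. Unique ergodicity of projective processes over the full equation was obtained recently in \cite{LLL,PR}. To our knowledge, neither of the two identities has been proved for the Navier--Stokes equations, even with noise in every mode.

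In this paper we prove the entropy formula under (S) alone, and the Kaplan--Yorke formula whenever $\lambda_1\neq0$. There are three difficulties.

The first is the absence of a reference volume. In \cite{LY1,LY2} the stationary measure has a density, and this has no analogue here. We compute all volumes in finite-dimensional spaces of perturbations of the noise. For the entropy we adapt Ma\~n\'e's proof of Pesin's formula \cite{Ma}, using a partition that locates the solution from a finite piece of the noise. For the dimension we classify pairs of orbits by the last time they were apart, as Falconer \cite{Fa} and Jordan, Pollicott and Simon \cite{JPS} do for self-affine sets and measures.

The second is that additive noise does not act directly on the difference of two solutions. We verify a H\"ormander condition for a solution together with its normalized difference from another one. The use of diagonal commutators in this verification comes from \cite{BP}. On the full lattice, we find that the remaining algebra reduces to comparing poles of rational functions.

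The third is that this H\"ormander property is qualitative, whereas we must use it uniformly over pairs of points of the attractor. No uniform $H^1$ bound is available for their normalized differences. Zhou \cite{Z} met a similar lack of higher order estimates for the primitive equations with fractional noise. He proved that the solution operator is compact, by combining the Aubin--Lions lemma with continuous dependence on the data, and took the image of an absorbing ball. (Ju \cite{J} had used this argument for the deterministic equations.) We apply the same idea to the system for normalized differences. The direction between two orbits then lies in a fixed compact set after every step in which their distance does not drop sharply, and a telescoping sum shows that most steps are of this kind. Compactness is also combined with approximate controllability, for the purpose of mixing, in \cite{KNS}.

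Section 2 contains the preliminaries, including the compactness result. The theorems are stated in Section 3 and proved in Section 4. The appendix contains the a priori estimates and the bracket computation. The letter $C$ denotes constants whose value may vary.

\section{Preliminaries}

Let $\HH$ be the space of mean-zero functions in $L^2(\mathbb T^2)$, with norm $|\cdot|$ and inner product $\langle\cdot,\cdot\rangle$. We use the same symbols on $\HH^2$. Let $\VV=\HH\cap H^1$, $\|u\|=|\nabla u|$ and $A=-\Delta$. From now on $x,y$ denote points of $\HH$, and $B_r(x)$ is a closed ball in $\HH$.

Let $\Omega=\{\omega\in C(\R;\R^d):\omega(0)=0\}$, with its Borel $\sigma$-algebra $\mathcal F$ and the law $\mathbb P$ of $W$. The shifts $\theta_t\omega=\omega(t+\cdot)-\omega(t)$ preserve $\mathbb P$, and $\theta_1$ is ergodic. Let $\WW=\{w\in C([0,1];\R^d):w(0)=0\}$ with the supremum norm, and write $w_j=\theta_j\omega|_{[0,1]}$ for $j\in\Z$.

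The Cameron--Martin norm $\|\cdot\|_*$ of $\mathbb P$ is shift invariant, and $|\phi(t)-\phi(s)|\le|t-s|^H\|\phi\|_*$. For step functions $\psi$, the variance of $\int\psi\cdot dW$ is $c_H\int|\hat\psi(\tau)|^2|\tau|^{1-2H}d\tau$. By duality,
\[
\|\phi\|_*^2\le C\int|\hat\phi(\tau)|^2|\tau|^{1+2H}d\tau<\infty\qquad\text{for }\phi\in C_c^\infty((0,1);\R^d).
\]
Fix a sequence $(\phi_i)$ of such functions with $\|\phi_i\|_*\le1$, whose span is dense in $C_c^\infty((0,1);\R^d)$ for the supremum norm. Put $\phi_{i,j}=\phi_i(\cdot-j)$.

\begin{definition}
A path $w\in\WW$ is \emph{rough} if, for almost every $t\in(0,1)$, every point of $\R^d$ is a limit point of the sequence $2^{nH}\big(w(t+2^{-n})-w(t)\big)$.
\end{definition}

For $w=W$ and fixed $t$, this sequence is stationary and Gaussian, and its correlations tend to zero. It is therefore ergodic, and by Fubini's theorem almost every path is rough. We fix a compact set $\mathcal R\subset\WW$ of rough paths with $\mathbb P(w_0\in\mathcal R)>\frac34$.

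Equation \eqref{NS} is solved for each continuous path $\omega$ by passing to $u-G\omega$. Let $S_n(x,\omega)$ be the solution at time $n$ with initial value $x$. It depends only on $\omega|_{[0,n]}$, and we regard $S=S_1$ as a map on $\HH\times\WW$. For $\rho\ge0$ we also consider the system for $U=(u,\xi)$ given by
\begin{equation}\label{big}
\begin{gathered}
dU=\mathbf F(U)\,dt+(G\,dw,0),\\
\mathbf F(U)=\big(f-\nu Au-B(u,u),\ -\nu A\xi-\tB(u,\xi)-\rho B(\xi,\xi)\big).
\end{gathered}
\end{equation}
For $\rho>0$ it says that $u$ and $u+\rho\xi$ both solve \eqref{NS}. For $\rho=0$ it is \eqref{NS} together with its linearization. Its time-one map is
\[
\hS(\rho,x,\xi,w)=\Big(S(x,w),\ \int_0^1D_xS(x+s\rho\xi,w)\xi\,ds\Big).
\]
The following facts are proved in Section 5.1.

\begin{lemma}\label{apriori}
The maps $S_n$ and $\hS$ are smooth. If $\xi(0)\ne0$ in \eqref{big}, then $\xi(t)\neq0$ for all $t$; hence $S(\cdot,w)$ and $D_xS$ are injective. There are random variables $R\ge0$ and $\ell\ge2R+2$ with $\mathbb E\ell<\infty$ such that, with
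\[
\BB(\omega)=B_{R(\omega)+1}(0),\qquad L_n(\omega)=\sum_{j=0}^{n-1}\ell(\theta_j\omega),
\]
the following hold almost surely for all $n\ge1$.
\begin{itemize}
\item[(a)] $|S_n(x,\omega)|\le e^{-\nu n/2}(|x|-R(\omega))+R(\theta_n\omega)$ for all $x\in\HH$.
\item[(b)] If $x\in\BB(\omega)$, the first and second derivatives of $S_n$ are bounded by $e^{L_n(\omega)}$ on the ball of radius $e^{-L_n(\omega)}$ about $(x,\omega)$, paths being measured in the supremum norm on $[0,n]$.
\item[(c)] $S_n(\BB(\omega),\omega)$ is covered by at most $e^{L_n(\omega)}$ sets of diameter at most $\ell(\omega)e^{-n}$.
\end{itemize}
\end{lemma}

The next proof is the argument of \cite[Section 4.3]{Z}, applied to \eqref{big}.

\begin{proposition}\label{compact}
If $(\rho_n,x_n,\xi_n)$ is bounded and $w_n$ converges in $\WW$, then $\hS(\rho_n,x_n,\xi_n,w_n)$ has a convergent subsequence in $\HH^2$. The derivatives $D_xS$ and $D_U\hS=D_{(x,\xi)}\hS$ are compact operators.
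\end{proposition}

\begin{proof}
We may assume that $\rho_n$ converges. Let $U_n$ be the corresponding solutions. By the estimates of Section 5.1, $U_n-(Gw_n,0)$ is bounded in $L^2(0,1;\VV^2)\cap H^1(0,1;(\VV')^2)$. By the Aubin--Lions lemma a subsequence converges in $L^2(0,1;\HH^2)$. Along a further subsequence, $U_n(t_0)$ converges in $\HH^2$ for some $t_0\in(0,1)$. The solution on $[t_0,1]$ depends continuously on $\rho$, the initial value and the path, so $U_n(1)$ converges. Finally, the Fr\'echet derivative of a compact map is compact.
\end{proof}

Assumption (S) enters only through the following proposition, proved in Section 5.2.

\begin{proposition}\label{dense}
Let $\rho\ge0$ and $x,\xi\in\HH$ with $\xi\ne0$, and let $w$ be rough. Then the vectors $D_w\hS(\rho,x,\xi,w)\phi_i$, $i\ge1$, span a dense subspace of $\HH^2$.
\end{proposition}

By Lemma \ref{apriori}(a), the balls $\BB(\omega)$ are forward invariant and absorbing. By Proposition \ref{compact} their images are relatively compact. As in \cite{CrF,Z}, the random attractor is the compact set
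\[
\mathcal A(\omega)=\bigcap_{n\ge1}\overline{S_n(\BB(\theta_{-n}\omega),\theta_{-n}\omega)} .
\]

\begin{definition}
Let $\Theta(\omega,x)=(\theta_1\omega,S_1(x,\omega))$. A \emph{stationary state} is a $\Theta$-invariant probability measure $\pi(d\omega,dx)=\mu_\omega(dx)\mathbb P(d\omega)$ on $\Omega\times\HH$ such that $\mu_\omega$ is a measurable function of $\omega|_{(-\infty,0]}$. The $\mu_\omega$ are its \emph{sample measures}.
\end{definition}

Since $\Theta$ is injective, it is an automorphism of a Borel set of full $\pi$-measure. For $z=(\omega,x)$ in this set and $j\in\Z$ we write $z_j=\Theta^jz=(\theta_j\omega,x_j)$. The law of $x_{-n}$ does not depend on $n$, so Lemma \ref{apriori}(a) gives $|x|\le R(\omega)$ almost everywhere. Hence $\mu_\omega(\mathcal A(\omega))=1$. Null sets will be discarded together with their orbits.

The stationary states form a nonempty compact convex set \cite{Cr,CrF}. Its extreme points are ergodic, because invariant sets are determined by backward time averages and thus by $x$ and $\omega|_{(-\infty,0]}$. For $H=\frac12$, stationary states correspond one-to-one to stationary measures $\mu=\mathbb E\mu_\omega$ of the time-one Markov chain \cite[Section 4.2]{KS}.

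Fix an ergodic stationary state $\pi$. The measure $\pi^{(2)}=\mu_\omega(dx)\mu_\omega(dy)\mathbb P(d\omega)$ is invariant under the two-point motion. For a finite-dimensional subspace $\LL$ of the Cameron--Martin space, we have the usual decomposition $\omega=\omega^\perp+\zeta$, where $\zeta$ is standard Gaussian in $(\LL,\|\cdot\|_*)$ and independent of $\omega^\perp$.

\begin{lemma}\label{indep}
If $\LL$ is spanned by finitely many $\phi_{i,j}$ with $j\ge s$, then under $\pi^{(2)}$ the vector $\zeta$ is independent of $(\omega^\perp,x_s,y_s)$.
\end{lemma}

\begin{proof}
Given $\omega$, the pair $(x_s,y_s)$ has law $\mu_{\theta_s\omega}\otimes\mu_{\theta_s\omega}$. This depends only on the increments of $\omega$ before time $s$, and these are increments of $\omega^\perp$.
\end{proof}

The cocycle $J^n(z)=D_xS_n(x,\omega)$ is compact and injective, and $\log^+\|J^1\|\le\ell$. We use the multiplicative ergodic theorem in the following form.

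\begin{theorem}[\cite{Ru,LL}]\label{MET}
There are constants $\lambda_1\ge\lambda_2\ge\cdots$ in $[-\infty,\infty)$, tending to $-\infty$, such that $\frac1n\log\|\wedge^mJ^n\|\to\Lambda_m$ almost everywhere for each $m$. Set $\lambda_0=+\infty$, and suppose that $\lambda_{m+1}<\lambda'<\lambda''<\lambda_m$. Then there is a measurable splitting $\HH=E(z)\oplus F(z)$ with $\dim E=m$, $J^1E(z)=E(z_1)$ and $J^1F(z)\subset F(z_1)$, and
\[
\tfrac1n\log|\det(J^n|_E)|\to\Lambda_m\quad\text{almost everywhere.}
\]
Let $\Pi(z)$ be the projection onto $E(z)$ along $F(z)$. There is a measurable $Q\ge1$, with $\log Q(z_n)=o(|n|)$ as $n\to\pm\infty$, such that for $n\ge0$ and $v\in E$
\begin{equation}\label{dich}
\|\Pi\|+\|1-\Pi\|\le Q,\qquad\|J^n(1-\Pi)\|\le Qe^{\lambda'n},\qquad|J^nv|\ge Q^{-1}e^{\lambda''n}|v| .
\end{equation}
\end{theorem}

If $\lambda_{k+1}=-\infty$, we read \eqref{KY} as $\dKY=k$.

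Finally we recall the entropy of a random dynamical system \cite{Bo}. Let $\Ent$ denote Shannon entropy with respect to $\pi$. For a countable partition $\PP$ of $\Omega\times\HH$ with $\Ent(\PP)<\infty$, put
\[
\PP_n=\bigvee_{j=0}^{n-1}\Theta^{-j}\PP,\qquad h(\PP)=\lim_{n\to\infty}\frac1n\Ent(\PP_n|\mathcal F)=\Ent\Big(\PP\Big|\mathcal F\vee\bigvee_{j\ge1}\Theta^j\PP\Big).
\]
The entropy is $h(\pi)=\sup_\PP h(\PP)$, and finite partitions suffice in the supremum. Call the list of the elements of $\PP$ containing $z_0,\dots,z_{-n+1}$ the \emph{backward $n$-name} of $z$. By the relative Shannon--McMillan--Breiman theorem, for almost every $z$ the points over $\omega$ with the same backward $n$-name have $\mu_\omega$-measure $e^{-nh(\PP)+o(n)}$.

\section{Main Result}

Our main theorem is the following.

\begin{theorem}\label{main}
Let $\nu>0$ and $H\in(0,1)$, assume {\rm(S)}, and let $\pi$ be an ergodic stationary state of \eqref{NS} with $\lambda_1\ne0$. Then, for $\mathbb P$-almost every $\omega$,
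\begin{equation}\label{dimformula}
\lim_{r\to0}\frac{\log\mu_\omega(B_r(x))}{\log r}=\dKY\qquad\text{for $\mu_\omega$-almost every }x .
\end{equation}
In particular, the Hausdorff dimension of $\mathcal A(\omega)$ is at least $\dKY$.
\end{theorem}

The proof needs to know that $\mu_\omega$ has no atoms when $\lambda_1>0$. This follows from our second theorem, which has no restriction on the exponents.

\begin{theorem}\label{pesin}
Let $\nu>0$ and $H\in(0,1)$, and assume {\rm(S)}. Every ergodic stationary state of \eqref{NS} satisfies
\[
h(\pi)=\sum_{i\ge1}\max(\lambda_i,0).
\]
\end{theorem}

\begin{Rem}\ \\
{\bf(1)} For white noise of the form \eqref{four} and $f=0$, the stationary measure is unique and mixing \cite{HM1,HM2}. The theorems describe its sample measures at every viscosity.\\
{\bf(2)} Multiple exponents are allowed, as are zero exponents below a positive $\lambda_1$ and exponents equal to $-\infty$.\\
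{\bf(3)} We do not determine the sign of $\lambda_1$, which is expected to be positive at small viscosity. Theorem \ref{pesin} shows that $\lambda_1>0$ is equivalent to positive entropy.\\
{\bf(4)} When $\lambda_1=0$, we prove only that the upper limit in \eqref{dimformula} is at most $\dKY$.\\
{\bf(5)} As in \cite{LY2}, the equality concerns the sample measures. The attractor as a set may have larger dimension.
\end{Rem}

\section{Proof Of Main Result}

We first prove estimates along typical orbits and deduce Theorem \ref{pesin}. We then study pairs of orbits and prove Theorem \ref{main}.

\medskip
\noindent{\bf 4.1. Covering And Volume Estimates.}
Call $m\ge0$ \emph{admissible} if $\lambda_{m+1}<\min(\lambda_m,0)$. The smallest admissible index is the number $m_0$ of nonnegative exponents, and $\Lambda_{m_0}=\sum_i\lambda_i^+$. Fix an admissible $m$ and numbers $\lambda$ and $g>0$ with
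\[
\lambda_{m+1}<\lambda-2g<\lambda+2g<\min(\lambda_m,0).
\]
Apply Theorem \ref{MET} with $\lambda'=\lambda-2g$ and $\lambda''=\lambda+2g$. Put $K=\mathbb E\ell+1$, and fix $\alpha\ge K+2|\lambda|+1$ and $Q_0$ with $\pi(Q\le Q_0)>0$. Let $\e>0$ be small in terms of these data. \emph{In this section the constants $C,C_1,C_2,\dots$ do not depend on $\e$.}

For $T_*$ large, there is a set $\Gamma\subset\{Q\le Q_0\}$ of positive measure such that, for $z\in\Gamma$ and all $T\ge T_*$,
\begin{equation}\label{Gamma}
L_T(\omega)\le KT,\qquad L_T(\theta_{-T}\omega)\le KT,\qquad\big|\log|\det(J^T|_E)|-T\Lambda_m\big|\le\e T .
\end{equation}
We take $T_*$ as large as is needed below, in terms of $\e$ and the fixed data. Since $\Theta$ is aperiodic, we may then shrink $\Gamma$ so that all return times are at least $T_*$. An \emph{itinerary} is a list $t_0<\dots<t_I$ of consecutive times at which an orbit visits $\Gamma$, and we write $T_i=t_{i+1}-t_i$. In an interval of $n\ge T_*$ integers, the number of possible sets of visiting times is at most $(T_*+1)^{n/T_*+1}\le e^{\e n}$.

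Let $z\in\Gamma$ and $T\ge T_*$. Let $v$ be the difference of two points within $2e^{-\alpha T}$ of $x$, and let $v'$ be the difference of their images under $S_T(\cdot,\omega)$. Lemma \ref{apriori}(b) gives $|v'-J^Tv|\le2e^{(K-\alpha)T}|v|$. With \eqref{dich} and $T_*$ large, we obtain
\begin{equation}\label{block}
|v'-J^T\Pi v|\le\frac{e^{\lambda T}}{10Q_0}|v|,\qquad|J^T\Pi v|\ge4e^{\lambda T}|\Pi v| .
\end{equation}

\begin{lemma}\label{cover}
Let $X\subset\Gamma$ be a set whose points share the path $\omega|_{[0,\infty)}$ and the itinerary $0=t_0<\dots<t_I$. Suppose their $\HH$-components form a set of diameter at most $r\le e^{-\alpha\max T_i}$. Then $X$ is a union of at most $e^{(\Lambda_m-m\lambda+2\e)t_I}$ cells, in each of which the points $x_{t_i}$ form a set of diameter at most $re^{\lambda t_i}$ for every $i\le I$.
\end{lemma}

\begin{proof}
Pick $z\in X$ and put $r'=re^{\lambda T_0}$. By \eqref{block}, the points $x_{t_1}$ lie within $r'/10$ of a translate of the ellipsoid $J^{T_0}\{v\in E(z):|v|\le Q_0r\}$. Its semi-axes are at least $r'$. By \eqref{Gamma} it is covered by at most
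\[
CQ_0^me^{(\Lambda_m+\e-m\lambda)T_0}\le e^{(\Lambda_m-m\lambda+2\e)T_0}
\]
balls of radius $r'/4$. This splits $X$ into pieces of diameter at most $r'$ at time $t_1$. Repeat the argument in each piece.
\end{proof}

\begin{lemma}\label{volume}
Let $m\ge1$ and $b\in\{1,2\}$, and let $z\in\Gamma$ have itinerary $0=t_0<\dots<t_I$. Let $O$ be an open subset of a Euclidean space of dimension $bm$, and let $\Psi_0:O\to\HH^b$ be $C^1$. Define $\Psi_i$ by applying $S_{t_i}(\cdot,\omega)$ to each component of $\Psi_0$. Suppose that, for some $1\le i_0\le I$ and $\beta>0$,
\begin{equation}\label{stretch}
|\Psi_{i_0}(\zeta)-\Psi_{i_0}(\zeta')|\ge\beta|\zeta-\zeta'|\ge e^{\lambda t_{i_0}}|\Psi_0(\zeta)-\Psi_0(\zeta')|\qquad(\zeta,\zeta'\in O).
\end{equation}
Let $O'\subset O$ be the open set on which each component of $\Psi_i$ is at distance less than $2e^{-\alpha T_i}$ from $x_{t_i}$, for all $i<I$. Then, for Borel sets $Y\subset E(z_{t_I})^b$,
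\[
\vol\{\zeta\in O':\Pi(z_{t_I})\Psi_I(\zeta)\in Y\}\le(2/\beta)^{bm}e^{-b(\Lambda_m-2\e)(t_I-t_{i_0})}\vol Y .
\]
\end{lemma}

\begin{proof}
Let $\Pi_i=\Pi(z_{t_i})$ and $A_i=J^{T_i}(z_{t_i})|_E$ act on each component. For $\zeta\ne\zeta'$ in $O'$, put $v_i=\Psi_i(\zeta)-\Psi_i(\zeta')$. By \eqref{block},
\begin{align*}
|v_{i+1}|\ge e^{\lambda T_i}|v_i|\ &\Longrightarrow\ |(1-\Pi_{i+1})v_{i+1}|\le\tfrac1{10}|v_{i+1}|\ \Longrightarrow\ |v_{i+1}|\le2|\Pi_{i+1}v_{i+1}|,\\
|v_i|\le2|\Pi_iv_i|\ &\Longrightarrow\ |v_{i+1}|\ge e^{\lambda T_i}|v_i|\ \text{ and }\ |A_i^{-1}\Pi_{i+1}v_{i+1}-\Pi_iv_i|\le\tfrac12|\Pi_iv_i| .
\end{align*}
By \eqref{stretch}, the first premise holds for some $i<i_0$. Hence $|v_i|\le2|\Pi_iv_i|$ for all $i\ge i_0$. In particular $|\Pi_{i_0}v_{i_0}|\ge\frac\beta2|\zeta-\zeta'|$ and $\Pi_Iv_I\neq0$, so $\Pi_I\Psi_I$ is injective on $O'$.

Letting $\zeta'\to\zeta$ gives the same inequalities for tangent vectors. Thus the Jacobian of $\Pi_{i_0}\Psi_{i_0}$ is at least $(\beta/2)^{bm}$. Each further step multiplies it by at least $2^{-bm}|\det A_i|^b\ge e^{b(\Lambda_m-2\e)T_i}$. The change of variables formula finishes the proof.
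\end{proof}

By Birkhoff's theorem for $\Theta^{-1}$, there are a set $\GG\subset\Gamma$ of positive measure and an integer $n_0$, which we take large, with the following property. For $z\in\GG$, $n\ge n_0$ and $T=\lfloor\e n\rfloor$:
\begin{itemize}
\item[(G1)] every interval $\mathcal I\subset[-2n,0]$ of at least $T$ integers contains a visit to $\Gamma$, satisfies $\sum_{j\in\mathcal I}\ell(\theta_j\omega)\le K|\mathcal I|$, and has $w_j\in\mathcal R$ for at least three quarters of its elements;
\item[(G2)] $Q(z_j)\le e^T$ for $-2n\le j\le0$.
\end{itemize}
Write $\GG_\omega=\{x:(\omega,x)\in\GG\}$. By (G1), the itinerary of $z\in\GG$ in $(-n,0]$ satisfies $t_0\le-n+T$, $t_I=0$ and $T_i\le T$.

\begin{lemma}\label{upper}
For $n\ge n_0$, the set $\GG_\omega$ is a union of at most $e^{(\Lambda_m-m\lambda+C\e)n}$ cells such that two points $x,y$ of one cell satisfy $|x-y|\le e^{\lambda n}$, and $|x_j-y_j|\le e^{-T}$ for $-n+T\le j\le0$.
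\end{lemma}

\begin{proof}
Fix one of the at most $e^{\e n}$ itineraries in $(-n,0]$. Apply Lemma \ref{apriori}(c) over the $\lceil(\alpha+K)T\rceil$ steps before $t_0$. By (G1), the points $x_{t_0}$ are covered by $e^{CT}$ sets of diameter at most $e^{-\alpha T}$. Apply Lemma \ref{cover} to each of them. The diameter of a cell at time $0$ is at most $e^{-\alpha T+\lambda(n-T)}\le e^{\lambda n}$. Between two visits, distances grow by a factor of at most $e^{KT}$, which gives the last claim.
\end{proof}

\medskip
\noindent{\bf 4.2. Proof Of Theorem \ref{pesin}.} We take $m=m_0$.

\smallskip
\noindent{\bf Step 1:} The upper bound, by a counting argument of Katok \cite{Ka}.\\
Let $\PP$ be a finite partition and $\delta>0$. Choose compact subsets of its elements with total measure greater than $1-\delta$. They are at positive distance from one another. There is a set $\GG'\subset\GG$ of positive measure on which, for all sufficiently large $n$, two things hold: at most $\delta n$ of the points $z_0,\dots,z_{-n+1}$ miss these compact sets, and the backward $n$-name has $\mu_\omega$-measure at most $e^{-n(h(\PP)-\e)}$.

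For large $n$, two points of $\GG'_\omega$ in one cell of Lemma \ref{upper} have names that agree except at the earliest $T$ times and at most $2\delta n$ others. The number of names in a cell is therefore at most $e^{(C\e+\eta(\delta))n}$, where $C$ depends on $\PP$ and $\eta(\delta)\to0$ as $\delta\to0$. Since $\mu_\omega(\GG'_\omega)>0$ with positive probability,
\[
h(\PP)\le\Lambda_m-m\lambda+C\e+\eta(\delta).
\]
Let $\delta,\e\to0$ and then $\lambda\uparrow0$. This gives $h(\pi)\le\Lambda_m$. In the remaining steps we may assume $m\ge1$.

\smallskip
\noindent{\bf Step 2:} A partition of finite entropy.\\
Let $z\in\Gamma$ have first return time $\tau$. Put $p=p(\tau)=\lceil2\alpha\tau\rceil$ and $\varrho=\lceil|x_{-p}|\rceil$, so that $\varrho\le R(\theta_{-p}\omega)+1\le Kp$. The set $X=S_p(B_\varrho(0),\theta_{-p}\omega)$ contains $x$ and depends only on $\tau$, $\varrho$ and $\omega|_{[-p,0]}$. By Lemma \ref{apriori}(c) and \eqref{Gamma}, it is covered by at most $e^{Kp}$ sets of diameter at most $Kpe^{-p}<\frac12e^{-\alpha\tau}$.

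Enumerate the finite lists of points of a countable dense subset of $\HH$. Take the first list of length at most $e^{Kp}$ whose closed $\frac12e^{-\alpha\tau}$-neighbourhood contains $X$. This is a Borel function of $(\tau,\varrho,\omega|_{[-p,0]})$. Label $z$ by $\tau$, $\varrho$ and the position of the first point of the list within $\frac12e^{-\alpha\tau}$ of $x$. Let $\PP$ consist of the level sets of the label and the complement of $\Gamma$.

There are at most $e^{C\tau}$ labels with a given $\tau$, and $\int_\Gamma\tau\,d\pi=1$ by Kac's lemma. Hence $\Ent(\PP)<\infty$. If $z,z'\in\Gamma$ have the same label, then
\begin{equation}\label{label}
\omega=\omega'\text{ on }[-p(\tau),0]\quad\Longrightarrow\quad|x-x'|\le e^{-\alpha\tau}.
\end{equation}

\smallskip
\noindent{\bf Step 3:} Reduction to a finite-dimensional conditional law.\\
Let $\mathcal B=\sigma(\omega|_{[0,\infty)})$. The $\sigma$-algebras $\Theta^j\mathcal B$ increase to $\mathcal F$, so
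\begin{equation}\label{onesided}
\frac1n\Ent(\PP_n|\mathcal B)=\frac1n\sum_{j<n}\Ent\big(\PP\,\big|\,\Theta^j(\PP_j\vee\mathcal B)\big)\longrightarrow h(\PP).
\end{equation}
For a $\sigma$-algebra $\mathcal B'\supset\mathcal B$, let $\gamma_n(\mathcal B')(z)$ be the conditional probability, given $\mathcal B'$, of the element of $\PP_n$ containing $z$. The ratio $\gamma_n(\mathcal B)/\gamma_n(\mathcal B')$ has mean at most one. By the Borel--Cantelli lemma, almost surely
\begin{equation}\label{ratio}
\gamma_n(\mathcal B)\le n^2\gamma_n(\mathcal B')\quad\text{for all large }n.
\end{equation}
Let $\LL$ be spanned by $m$ linearly independent functions $\phi_{i,-1}$. Let $\mathcal B'$ be generated by $\omega^\perp$, $x_{-1}$ and the dyadic cube of a given size that contains $\zeta$. There are countably many such $\mathcal B'$, so \eqref{ratio} holds for all of them at once. By Lemma \ref{indep}, conditionally on $\mathcal B'$ the point $z$ is a function of $\zeta$, and $\zeta$ has a bounded density on its cube.

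\smallskip
\noindent{\bf Step 4:} The lower bound.\\
Fix a typical $z$, with visits $0\le t_0<t_1<\cdots$ to $\Gamma$. The path $w_{-1}$ is rough. By Proposition \ref{dense} we can choose $\LL$ so that $D_\zeta x(\LL)\oplus F(z)=\HH$. By \eqref{dich}, the least singular value of $D_\zeta x_t$ is at least $c(z)e^{(\lambda+2g)t}$ for large $t$. Hence the maps $\Psi_i:\zeta\mapsto x_{t_i}$ satisfy \eqref{stretch} on a small ball $O$ about $\zeta$, for some $i_0$ and $\beta$, with time counted from $t_0$.

Since $T_i=o(t_i)$, we have $p(T_i)\le t_i$ for all but finitely many $i$. Let $\zeta'$ lie in the cube of $\zeta$ and give a point $z'$ in the same element of $\PP_n$ as $z$. The two paths agree on $[0,\infty)$. So \eqref{label} gives $|x_{t_i}-x'_{t_i}|\le e^{-\alpha T_i}$ whenever $p(T_i)\le t_i<n$. We take the cube so small that it lies in $O$ and this inequality also holds for the finitely many exceptional $i$.

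Apply Lemma \ref{volume} with $b=1$, with $t_I$ the last visit before $n$, and with $Y$ a ball of radius $Q_0$. It gives
\[
\gamma_n(\mathcal B')(z)\le c'(z)e^{-(\Lambda_m-2\e)t_I},\qquad t_I/n\to1 .
\]
By \eqref{ratio}, Fatou's lemma and \eqref{onesided}, we get $h(\pi)\ge h(\PP)\ge\Lambda_m-2\e$. Let $\e\to0$.\hfill$\square$

\medskip
\noindent{\bf 4.3. Estimates For Pairs Of Orbits.}
The next lemma is where compactness makes Proposition \ref{dense} quantitative. We write $\partial_{i,j}$ for the derivative with respect to the path in the direction $\phi_{i,j}$.

\begin{lemma}\label{observe}
For every $K'\ge1$ there are $N$ and $C$ with the following property. Let $T\ge8$ and $L_T(\omega)\le K'T$, and suppose $w_j\in\mathcal R$ for at least three quarters of the $j\in[0,T)$. Let $x_j,y_j$ be the orbits of two points $x_0,y_0\in\BB(\omega)$, and let
\[
p_j=D_xS(x_j,w_j)^*p_{j+1},\qquad q_j=D_xS(y_j,w_j)^*q_{j+1},\qquad|(p_T,q_T)|=1 .
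\]
If $|x_T-y_T|\ge e^{-K'T}$ and $|(p_0,q_0)|\ge e^{-K'T}$, then
\[
\max_{i\le N,\ 0\le j<T}\big|\langle p_T,\partial_{i,j}x_T\rangle+\langle q_T,\partial_{i,j}y_T\rangle\big|\ge e^{-CT}.
\]
\end{lemma}

\begin{proof}
Put $\ell_j=\ell(\theta_j\omega)$, $\rho_j=|x_j-y_j|$ and $\xi_j=(y_j-x_j)/\rho_j$. We have $\rho_0\le e^{\ell_0}$ and $\rho_{j+1}\le e^{\ell_j}\rho_j$. Hence $e^{-2K'T}\le\rho_j\le e^{2K'T}$ for $j\le T$. Define
\[
P_j=(p_j+q_j,\ \rho_jq_j),\qquad P_j'=(p_{j+1}+q_{j+1},\ \rho_jq_{j+1}).
\]
Evaluate the derivatives of $\hS$ at $(\rho_j,x_j,\xi_j,w_j)$. The linear change of variables $y=x+\rho_j\xi$ gives
\begin{equation}\label{dual}
P_j=(D_U\hS)^*P'_j,\qquad\langle P'_j,D_w\hS\phi_i\rangle=\langle p_T,\partial_{i,j}x_T\rangle+\langle q_T,\partial_{i,j}y_T\rangle .
\end{equation}
By Lemma \ref{apriori}(b), $\|D_U\hS\|\le2e^{\ell_j}$. So the numbers
\[
\sigma_j=\ell_j+\log\frac{\rho_j}{\rho_{j+1}},\qquad\tau_j=\ell_j+\log\frac{2|P_j'|}{|P_j|}
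\]
are nonnegative. Moreover,
\[
|P'_j|\le e^{\sigma_j}|P_{j+1}|,\qquad|P_T|\le e^{CT},\qquad|P_0|\ge\tfrac12\min(1,\rho_0)|(p_0,q_0)|\ge e^{-CT}.
\]
Telescoping, first for $\sigma_j$ and then for $\tau_j$, gives
\[
\sum_{j<T}(\ell_j+\sigma_j+\tau_j)\le C_0T,
\]
with $C_0$ depending only on $K'$. The inequalities $|P_j|\le2e^{\ell_j}|P_j'|\le2e^{\ell_j+\sigma_j}|P_{j+1}|$ then give $|P_j'|\ge e^{-CT}$ for every $j<T$.

At least $5T/8$ indices satisfy both $w_j\in\mathcal R$ and $\ell_j+\sigma_j+\tau_j\le8C_0$. Two of them, $j-1$ and $j$, are consecutive. We have
\[
\Big(x_j,\ \frac{\rho_j}{\rho_{j-1}}\xi_j\Big)=\hS(\rho_{j-1},x_{j-1},\xi_{j-1},w_{j-1}),
\]
and $|x_{j-1}|$, $\rho_{j-1}$, $\rho_j$ and $\rho_{j-1}/\rho_j$ are bounded in terms of $C_0$. By Proposition \ref{compact}, $(\rho_j,x_j,\xi_j,w_j)$ lies in a compact set
\[
\mathbb K\subset[0,\infty)\times\HH\times\{|\xi|=1\}\times\mathcal R
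\]
that depends only on $K'$.

We claim that there is $N$ such that, at every point of $\mathbb K$,
\begin{equation}\label{uniform}
|(D_U\hS)^*P|\ge e^{-8C_0}|P|\quad\Longrightarrow\quad\max_{i\le N}|\langle P,D_w\hS\phi_i\rangle|\ge|P|/N .
\end{equation}
If not, there are counterexamples $P^N$ of norm one for every $N$. Along a subsequence their base points converge in $\mathbb K$ and $P^N$ converges weakly. The weak limit is orthogonal to every $D_w\hS\phi_i$ at the limiting point, so it is zero by Proposition \ref{dense}. The operator $D_U\hS$ is compact and depends continuously on the base point in norm. Hence $(D_U\hS)^*P^N\to0$, a contradiction.

Since $\tau_j\le8C_0$, we may apply \eqref{uniform} to $P'_j$. The lemma follows from \eqref{dual}.
\end{proof}

For $x,y\in\GG_\omega$, define the \emph{last separation time}
\[
\mathbf n(\omega,x,y)=\inf\big\{n\ge0:\ |x_{-n}-y_{-n}|\ge e^{-\alpha\lfloor\e\max(n,n_0)\rfloor}\big\}.
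\]

\begin{lemma}\label{pair}
Let $m\ge1$. For $n\ge n_0$ and all $r>0$,
\[
\pi^{(2)}\big\{x,y\in\GG_\omega,\ \mathbf n=n,\ |x-y|\le r\big\}\le r^me^{-(\Lambda_m-C\e)n}.
\]
\end{lemma}

\begin{proof}
Put $T=\lfloor\e n\rfloor$ and $s=-n-T$. At the cost of a factor $e^{\e n}$, fix the itinerary $t_0<\dots<t_I=0$ of $(\omega,x)$ in $(-n,0]$. By (G1), $T_i\le\lfloor\e\max(|t_i|,n_0)\rfloor$. So on our event
\begin{equation}\label{close}
|x_{-n}-y_{-n}|\ge e^{-\alpha T},\qquad|x_{t_i}-y_{t_i}|<e^{-\alpha T_i}\quad(i<I).
\end{equation}
Let $t=t_{i_0}$ be the first visit with $t-t_0\ge C_2T$, where $C_2$ is chosen below. It exists when $\e$ is small, and $t-s\le(C_2+3)T$.

\smallskip
\noindent{\bf Step 1:} Choice of $2m$ directions of the noise.\\
Let $z\in\GG$, $-2n\le i\le j\le0$ and $p\in F(z_j)^\perp$. Take $v\in E(z_i)$ with $J^{j-i}(z_i)v=\Pi(z_j)p$. Then $\langle J^{j-i}(z_i)^*p,v\rangle=|p|^2$. By \eqref{dich} and (G2),
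\begin{equation}\label{covector}
J^{j-i}(z_i)^*p\in F(z_i)^\perp,\qquad|J^{j-i}(z_i)^*p|\ge e^{-2T+(\lambda+2g)(j-i)}|p| .
\end{equation}
Consider the $2m$-dimensional space $\mathbb V=F(\theta_t\omega,x_t)^\perp\times F(\theta_t\omega,y_t)^\perp$. Pull $P\in\mathbb V$ back to time $-n$ along the two orbits. By (G1), \eqref{close} and \eqref{covector}, Lemma \ref{observe} applies on $[s,-n]$ with $K'=\alpha+2$. Therefore
\[
\max_{i\le N,\ s\le j<-n}\big|\langle P,\partial_{i,j}(x_t,y_t)\rangle\big|\ge e^{-CT+(\lambda+2g)(t-t_0)}|P|\qquad(P\in\mathbb V),
\]
where the derivatives are taken with $x_s,y_s$ fixed.

Among these $NT$ linear forms on $\mathbb V$, choose $2m$ whose determinant is largest in absolute value. By Cramer's rule, every other form is a combination of them with coefficients in $[-1,1]$. So the same bound holds for the chosen forms, up to a factor $2m$. Let $\LL$ be the span of the corresponding $\phi_{i,j}$. Since $\dim\LL=\dim\mathbb V$, transposition gives
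\[
|D_\omega(x_t,y_t)\phi|\ge e^{-C_1T+(\lambda+2g)(t-t_0)}\|\phi\|_*\qquad(\phi\in\LL),
\]
with $C_1$ independent of $C_2$. Choose $C_2=(C_1+3K+1)/(2g)$. Then
\begin{equation}\label{immersion}
|D_\omega(x_t,y_t)\phi|\ge2\beta\|\phi\|_*\quad(\phi\in\LL),\qquad\beta:=e^{3KT+\lambda(t-t_0)}\ge e^{-CT}.
\end{equation}
There are at most $(NT)^{2m}\le e^{\e n}$ possible spaces $\LL$. We fix one and add \eqref{immersion} to our event.

\smallskip
\noindent{\bf Step 2:} Localization.\\
Write $\omega=\omega^\perp+\zeta$ with $\zeta\in\LL$, and condition on $(\omega^\perp,x_s,y_s)$. By Lemma \ref{indep}, $\zeta$ remains standard Gaussian. The path after time $-n$ does not depend on $\zeta$. Let $Z\subset\LL$ be the set of $\zeta$ for which our event occurs, and put $\Psi_i(\zeta)=(x_{t_i},y_{t_i})$.

Tile $\LL$ by cubes of diameter $e^{-C_3T}$. Suppose that a cube $\mathcal Q$ contains a point $\zeta^*\in Z$, and let $O$ be the open ball of radius $2e^{-C_3T}$ about $\zeta^*$. For $\phi\in\LL$ we have $\sup|\phi|\le T\|\phi\|_*$. Hence Lemma \ref{apriori}(b) and (G1) give, for $C_3$ large,
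\[
\|D\Psi_0\|\le e^{3KT},\qquad\|D^2\Psi_{i_0}\|\le e^{CT}\qquad\text{on }O,
\]
with $C$ independent of $C_3$. Increasing $C_3$, we obtain $\|D\Psi_{i_0}-D\Psi_{i_0}(\zeta^*)\|\le\beta$ on $O$ and $\operatorname{diam}\Psi_0(\mathcal Q)\le e^{-\alpha T}$. By \eqref{immersion}, condition \eqref{stretch} holds on $O$, with time counted from $t_0$.

\smallskip
\noindent{\bf Step 3:} Counting.\\
Apply Lemma \ref{cover} to the orbits of the first point. It splits $Z\cap\mathcal Q$ into at most $e^{(\Lambda_m-m\lambda+2\e)n}$ cells. In each cell, $x_{t_i}$ varies by at most $e^{-\alpha T}$ and $x_0$ varies by at most $e^{\lambda n}$.

Take one point $z^*=(\omega^*,x^*)$ coming from a cell as the reference orbit in Lemma \ref{volume}, with $b=2$. By \eqref{close}, the whole cell lies in $O'$. Its image under $\Pi(z^*)\Psi_I$ lies in
\[
Y=\big\{(v,v')\in E(z^*)^2:\ |v-\Pi(z^*)x^*|\le Q_0e^{\lambda n},\ |v-v'|\le Q_0r\big\}.
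\]
So the cell has outer volume at most $r^me^{(m\lambda-2\Lambda_m+C\e)n}$. Summing over the cells,
\[
\vol(Z\cap\mathcal Q)\le r^me^{-(\Lambda_m-C\e)n}.
\]
The sum over all cubes of the maximum of the Gaussian density on the cube is at most $Ce^{2mC_3T}$. This proves the lemma.
\end{proof}

\medskip
\noindent{\bf 4.4. Proof Of Theorem \ref{main}.}
Let $\underline d(z)$ and $\overline d(z)$ be the lower and upper limits in \eqref{dimformula}. The map $S_1(\cdot,\omega)$ is Lipschitz on $\BB(\omega)$ and sends $\mu_\omega$ to $\mu_{\theta_1\omega}$. So neither function increases under $\Theta$. By ergodicity both are constant almost everywhere, and it suffices to estimate them on $\GG$.

\smallskip
\noindent{\bf Step 1:} The upper bound, for any value of $\lambda_1$.\\
Let $m$ be the number of exponents larger than $\lambda_{k+1}$. It is admissible, since $\lambda_{m+1}=\lambda_{k+1}<0$. By Lemma \ref{upper}, the points $x\in\GG_\omega$ with
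\[
\mu_\omega(B_{e^{\lambda n}}(x))\le n^{-2}e^{-(\Lambda_m-m\lambda+C\e)n}
\]
have measure at most $n^{-2}$. By the Borel--Cantelli lemma, $\overline d\le m+(\Lambda_m+C\e)/|\lambda|$. Let $\e\to0$ and then $\lambda\downarrow\lambda_{k+1}$. This gives
\[
\overline d\le m+\frac{\Lambda_m}{|\lambda_{k+1}|}=\dKY .
\]
If $\lambda_1<0$, then $\dKY=0$ and the proof is complete. From now on, $\lambda_1>0$.

\smallskip
\noindent{\bf Step 2:} The sample measures have no atoms.\\
The function $\mu_\omega(\{x\})$ is $\Theta$-invariant, hence equal to a constant $c$. If $c>0$, then $\mu_\omega$ consists of $1/c$ atoms. Then $\Ent(\PP_n|\mathcal F)\le\log(1/c)$ for all $\PP$ and $n$, so $h(\pi)=0$. This contradicts Theorem \ref{pesin}. Therefore $\pi^{(2)}\{x=y\}=0$.

\smallskip
\noindent{\bf Step 3:} Summation over the last separation time.\\
Let $\Lambda(s)$ be the piecewise linear interpolation of $m\mapsto\Lambda_m$. If $\lambda_{m_0+1}=-\infty$, take $s=m_0=\dKY$. Otherwise $\dKY>m_0$, and we take any $s\in[m_0,\dKY)$. In both cases $\Lambda(s)>0$, and $(s,\Lambda(s))$ is a convex combination of $(m',\Lambda_{m'})$ and $(m'',\Lambda_{m''})$ for some admissible $m',m''\ge1$.

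Make the choices of Section 4.1 for $m'$ and $m''$ together, with common $\alpha$, $Q_0$, $\Gamma$ and $\GG$. Then $\mathbf n$ is the same for both indices. The weighted geometric mean of the two bounds in Lemma \ref{pair} is $r^se^{-(\Lambda(s)-C\e)n}$. Fix $\e$ so small that this is summable in $n$, and put
\[
\Phi_r(z)=\mu_\omega\{y\in\GG_\omega\cap B_r(x):\ n_0\le\mathbf n(\omega,x,y)<\infty\}.
\]
We obtain $\int_\GG\Phi_r\,d\pi=O(r^s)$. By the Borel--Cantelli lemma, for almost every $z\in\GG$ we have $\Phi_{2e^{-j}}(z)\le j^2e^{-js}$ for all large $j$.

The other values of $\mathbf n$ do not contribute. If $\mathbf n=\infty$, then $|x_{-n}-y_{-n}|\to0$. By Poincar\'e recurrence for $\pi^{(2)}$ and Step 2, such pairs form a null set. Next, each $S_n(\cdot,\theta_{-n}\omega)$ is continuous and injective on the compact set $\mathcal A(\theta_{-n}\omega)$, so its inverse is uniformly continuous. Hence $\mathbf n<n_0$ implies $|x-y|\ge r_*(\omega)$ for some $r_*(\omega)>0$. Thus, for almost every $z\in\GG$,
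\begin{equation}\label{restricted}
\mu_\omega\big(\GG_\omega\cap B_{2e^{-j}}(x)\big)\le j^2e^{-js}\quad\text{for all large }j .
\end{equation}

\smallskip
\noindent{\bf Step 4:} Removal of the restriction to $\GG_\omega$.\\
Let $X_j$ be the set of $x\in\GG_\omega$ with $\mu_\omega(\GG_\omega\cap B_{2e^{-j}}(x))\le j^{-2}\mu_\omega(B_{e^{-j}}(x))$. Take a maximal subset of $X_j$ whose mutual distances exceed $2e^{-j}$. The balls of radius $2e^{-j}$ about its points cover $X_j$, and those of radius $e^{-j}$ are disjoint. Hence $\mu_\omega(X_j)\le j^{-2}$.

By the Borel--Cantelli lemma and \eqref{restricted}, almost every $z\in\GG$ satisfies $\mu_\omega(B_{e^{-j}}(x))\le j^4e^{-js}$ for all large $j$. So $\underline d\ge s$, and therefore $\underline d\ge\dKY$. This proves \eqref{dimformula}. The statement about $\mathcal A(\omega)$ follows from the mass distribution principle.\hfill$\square$

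\section{Appendix: A Priori Estimates And Brackets}

\noindent{\bf 5.1. Proof Of Lemma \ref{apriori}.}
We have $\langle B(u,v),v\rangle=0$ and $B(u,v)=\operatorname{div}(v\nabla^\perp\Delta^{-1}u)$. The Sobolev embeddings, including $L^{4/3}\subset H^{-1/2}$, give
\begin{equation}\label{bilinear}
\begin{gathered}
\|B(u,v)\|_{\VV'}\le C\min(|u|\,\|v\|,\|u\|\,|v|),\\
|B(u,v)|\le C\|u\|\,\|v\|,\qquad\|B(u,v)\|_{H^{-3/2}}\le C|u|\,|v| .
\end{gathered}
\end{equation}
Existence and uniqueness of $u-Gw$ in $L^2(0,1;\VV)\cap H^1(0,1;\VV')$ are classical \cite{KS,Te}.

\smallskip
\noindent{\it Energy estimates.} Divide $[0,1]$ into $M$ intervals $[s_i,s_{i+1}]$, and suppose that on each of them $\psi=G(w-w(s_i))$ satisfies $\|\psi\|_{C^2}\le\delta$. On such an interval, $v=u-\psi$ satisfies
\[
\tfrac12\tfrac d{dt}|v|^2+\nu\|v\|^2=\langle f-\nu A\psi-B(v+\psi,\psi),v\rangle\le C\delta|v|^2+C_\delta|v| .
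\]
At each $s_i$, the function $v$ jumps by at most $C\delta$ in $\HH$. Hence
\begin{equation}\label{energy}
\sup_{[0,1]}|u|^2+\int_0^1\|u\|^2dt\le C_\delta(|x|+M)^2 .
\end{equation}
If $\delta$ is a small enough constant, we also get $|u(1)|\le e^{-\nu/2}|x|+CM$.

Let $[w]$ be the $\frac H2$-H\"older seminorm, and put $\kappa(\omega)=1+[w_0]^{2/H}$. All moments of $\kappa$ are finite. For $w=w_0$, the small constant $\delta$ is achieved with $M\le C\kappa$. So $|S_1(x,\omega)|\le e^{-\nu/2}|x|+C\kappa(\omega)$, and (a) holds with
\[
R(\omega)=C\sum_{j\ge1}e^{-\nu(j-1)/2}\kappa(\theta_{-j}\omega).
\]
For paths within distance one of $w_0$, the same intervals and a larger constant $\delta$ give \eqref{energy} with $M\le C\kappa$. We set $\ell=C(R+\kappa)^8$ with $C$ large.

\smallskip
\noindent{\it Derivatives.} Let $\mathcal X=C([0,1];\HH)\cap L^2(0,1;\VV)$. By \eqref{bilinear}, $B$ is bounded from $\mathcal X\times\mathcal X$ to $L^2(0,1;\VV')$. The linear equation $\eta'+\nu A\eta+\tB(u,\eta)=\chi$ is uniquely solvable, and Gronwall's inequality gives
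\begin{equation}\label{linear}
\|\eta\|_{\mathcal X}+\|\eta'\|_{L^2\VV'}\le C\exp\Big(C\int_0^1\|u\|^2dt\Big)\big(|\eta(0)|+\|\chi\|_{L^2\VV'}\big).
\end{equation}
The equation for $u-Gw$ is polynomial, so the implicit function theorem shows that $S$ is smooth. Hence so are $S_n$ and $\hS$. The same holds on any time interval.

The first derivative of $u$ in a direction $(\eta_0,\phi)$ is $\eta+G\phi$, where $\eta(0)=\eta_0$ and $\chi=-\nu AG\phi-\tB(u,G\phi)$. The second derivative has zero initial value, and $-\chi$ equals $\tB$ applied to two first derivatives. By \eqref{energy} and \eqref{linear}, both are bounded by $\exp(C(R+\kappa)^2)$ within distance one of $\BB(\omega)\times\{w_0\}$. The chain rule gives (b).

The component $\xi$ of \eqref{big} solves the linear equation with $\chi=0$ and with $u$ replaced by $\bar u=u+\rho\xi/2$, which is the mean of two solutions of \eqref{NS}. So \eqref{energy} with $M=1$ and \eqref{linear} give the bounds used in Proposition \ref{compact}. Also $|\xi'+\nu A\xi|\le C\|\bar u\|\,\|\xi\|$, with $\|\bar u\|\in L^2(0,1)$. For solutions of such an inequality, vanishing at one time implies vanishing at all earlier times (backward uniqueness; see \cite{BT} or \cite[Section III.6]{Te}).

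\smallskip
\noindent{\it Covering.} Let $\eta$ be the difference of two solutions starting in $\BB(\omega)$. By Duhamel's formula and the last bound in \eqref{bilinear}, for $0\le s\le t\le1$,
\[
|\eta(t)-e^{-\nu(t-s)A}\eta(s)|\le C(R+\kappa)(t-s)^{1/4}\sup_{[s,t]}|\eta| .
\]
If $t-s=1/M$ with $M=\lceil C(R+\kappa)^4\rceil$ and $C$ large, the right side is at most $|\eta(s)|/10$. The Fourier modes with $\nu|j|^2\le3M$ span a space of dimension at most $CM$. On the other modes, $e^{-\nu A/M}$ has norm less than $\frac1{10}$.

Thus a family of solutions of diameter at most $r$ at time $s$ splits into $e^{CM}$ pieces whose low modes have diameter at most $r/10$. Each piece has diameter at most $3r/10<r/e$ at time $t$. Repeating this $M$ times gives at most $e^{CM^2}\le e^\ell$ pieces per unit time. Since $\operatorname{diam}\BB(\omega)\le\ell(\omega)$, (c) follows.\hfill$\square$

\medskip
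\noindent{\bf 5.2. Proof Of Proposition \ref{dense}.}
Let $P(1)\in\HH^2$ be orthogonal to all $D_w\hS\phi_i$. Let $U$ solve \eqref{big}, and let $P=(p,q)$ solve the adjoint equation $P'=-D\mathbf F(U)^*P$. By parabolic smoothing, $V=U-(Gw,0)$ and $P$ are $C^1$ on $(0,1)$ with values in every Sobolev space. We have
\[
0=\langle P(1),D_w\hS\phi\rangle=\int_0^1\langle p,G\phi'\rangle dt\qquad\big(\phi\in C_c^\infty((0,1);\R^d)\big).
\]
So $\langle p(t),Ga\rangle$ is constant for each $a\in\R^d$. We shall show that $P=0$ on $(0,1)$, which gives $P(1)=0$ by continuity.

\smallskip
\noindent{\bf Step 1:} Brackets annihilate $P$.\\
This is a pathwise form of the usual argument for H\"ormander's theorem; compare \cite{MP,FS}. Consider polynomial vector fields on pairs of smooth mean-zero functions, that is, finite sums of continuous multilinear maps. The bracket is $[X,Y]=DY\,X-DX\,Y$. Let $\mathfrak N$ be the space of fields $X$ with $\langle X(U(t)),P(t)\rangle=0$ on $(0,1)$. Write $\mathbf g_a=(Ga,0)$.

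Suppose that $\langle X(U(t)),P(t)\rangle$ is constant. With $a_\tau=w(t+\tau)-w(t)$, Taylor's formula gives
\[
\langle DX(U(t))\mathbf g_{a_\tau},P(t)\rangle=O(|a_\tau|^2+\tau).
\]
By roughness, for almost every $t$ and every $a$ there is a sequence $\tau\to0$ with $\tau^{-H}a_\tau\to a$. Dividing by $\tau^H$ and using continuity in $t$, we get $[\mathbf g_a,X]\in\mathfrak N$.

By iteration, all derivatives of $X$ of positive order in the directions $\mathbf g_a$ lie in $\mathfrak N$. As $X$ is a polynomial, $\langle X(V(t)+\mathbf g_a),P(t)\rangle$ does not depend on $a$. It therefore equals the original constant. Differentiate it in $t$ and then set $a=w(t)$. This gives $[\mathbf F,X]\in\mathfrak N$.

Let $\mathfrak L$ be the Lie algebra generated by $\mathbf F$ and the $\mathbf g_a$. By what we have shown and the Jacobi identity, $[\mathfrak L,\mathfrak N]\subset\mathfrak N$. Taking $X=\mathbf g_a$ gives $[\mathbf F,\mathbf g_a]\in\mathfrak N$. These brackets generate $[\mathfrak L,\mathfrak L]$ as an ideal, so $[\mathfrak L,\mathfrak L]\subset\mathfrak N$.

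\smallskip
\noindent{\bf Step 2:} We show that $p=0$.\\
We complexify, extending all pairings bilinearly. Let $e_j$ be the complex exponential with wave vector $j\in\Z^2\setminus\{0\}$, and let $a\times j=a_1j_2-a_2j_1$. Then
\[
\mathsf M_ae_j:=\tB(e_a,e_j)=c(a,j)e_{a+j},\qquad c(a,j)=(a\times j)\big(|a|^{-2}-|j|^{-2}\big),
\]
and we set $c(a,0)=0$. We have $[(\psi,0),[(\psi',0),\mathbf F]]=-(\tB(\psi,\psi'),0)$. By (S), every $(e_j,0)$ lies in $\mathfrak L$. Since $c(j^\perp,j-j^\perp)\ne0$, it also lies in $[\mathfrak L,\mathfrak L]$. Hence $p=0$.

The second component of $[(e_a,0),\mathbf F]$ is $-\mathsf M_a\xi$, whatever the value of $\rho$. Fix $t\in(0,1)$, and write $\xi=\xi(t)\neq0$ and $q=q(t)$. Step 1 now gives
\begin{equation}\label{comm}
\langle\mathsf M\xi,q\rangle=0\quad\text{for every iterated commutator $\mathsf M$ of two or more operators }\mathsf M_a .
\end{equation}

\smallskip
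\noindent{\bf Step 3:} Separation of the Fourier coefficients.\\
We have $[\mathsf M_a,\mathsf M_b]e_j=m_{a,b}(j)e_{j+a+b}$, where
\[
m_{a,b}(j)=c(a,j+b)c(b,j)-c(b,j+a)c(a,j).
\]
In particular $[\mathsf M_a,\mathsf M_{-a}]$ is diagonal. Its entries vanish at $j=\pm a$, and otherwise equal
\[
D_a(j)=(a\times j)^2\big(|a|^{-2}-|j|^{-2}\big)\big(|a-j|^{-2}-|a+j|^{-2}\big).
\]
For fixed $a$, this is a bounded odd function of $j$.

For fixed $j$, regard these expressions as rational functions of $a\in\mathbb C^2$, with $|a|^2$ meaning $a_1^2+a_2^2$. A rational identity that holds at all but finitely many $a\in\Z^2$ holds identically. The complex lines $\Sigma_j=\{-j+\sigma(1,\mathrm i):\sigma\in\mathbb C\}$ are distinct, and $|a+j'|^2$ vanishes identically on $\Sigma_j$ only for $j'=j$. On $\Sigma_j$ we have $a\times j=\sigma(j_2-\mathrm ij_1)$ and
\[
|a|^{-2}-|j|^{-2}=\varphi_j(\sigma):=\frac1{|j|^2-2\sigma(j_1+\mathrm ij_2)}-\frac1{|j|^2}.
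\]
Neither is identically zero. So $D_a(j)$ has a pole along $\Sigma_j$, while $D_a(j')$ has none there if $j'\ne\pm j$. Therefore the functions $a\mapsto D_a(j)$, with one $j$ from each pair $\pm j$, are linearly independent.

Fix $l_0\in\Z^2\setminus\{0\}$. For $j\ne0,-l_0$, put
\[
l=j+l_0,\qquad\delta_a(j)=D_a(l)-D_a(j),\qquad\gamma_j=\hat\xi_j\hat q_{-l}.
\]
The sequence $\gamma_j$ decreases rapidly. Commuting with $[\mathsf M_{a'},\mathsf M_{-a'}]$ multiplies the coefficient of $e_j\mapsto e_l$ by $\delta_{a'}(j)$. So \eqref{comm} gives
\[
\sum_j\delta_{a^1}(j)\cdots\delta_{a^N}(j)\,m_{a,l_0-a}(j)\,\gamma_j=0
\]
for all $N\ge0$, all nonzero $a^1,\dots,a^N\in\Z^2$ and all $a\ne0,l_0$.

Push the finite complex measure with masses $m_{a,l_0-a}(j)\gamma_j$ forward by the map $j\mapsto(\delta_{a'}(j))_{a'}$, which takes values in a compact product of intervals. The image measure annihilates all polynomials, so it vanishes by the Stone--Weierstrass theorem. Now $\delta_{a'}(j)=D_{a'}(l)+D_{a'}(-j)$ with $l\ne j$. By linear independence, the fibre of the map through $j$ is exactly $\{j,-l\}$. Hence
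\begin{equation}\label{fibre}
\sum_{j'\in\{j,-l\}}m_{a,l_0-a}(j')\,\gamma_{j'}=0,
\end{equation}
and this is an identity of rational functions of $a$.

\smallskip
\noindent{\bf Step 4:} We show that $q=0$.\\
Put $n=a+j$ and $b=l_0-a=l-n$. Exactly two products in \eqref{fibre} have the denominator $|n|^2$. They are $-c(b,n)c(a,j)\gamma_j$ and $c(a,-n)c(b,-l)\gamma_{-l}$. This is also true when $j=-l$, in which case both come from the single term of the sum. Multiply \eqref{fibre} by $|n|^2$ and restrict to $n=\sigma(1,\mathrm i)$. We obtain
\[
(l\times n)(n\times j)\big(\varphi_j(\sigma)\gamma_j-\varphi_l(\sigma)\gamma_{-l}\big)=0 .
\]
The first two factors are nonzero for $\sigma\neq0$. The only pole of $\varphi_j$ is $(j_1-\mathrm ij_2)/2$, and it differs from the pole of $\varphi_l$. Hence $\gamma_j=0$.

Since $l_0$ was arbitrary, $\hat\xi_j\hat q_{-l}=0$ whenever $l\ne j$. The function $\xi$ is real and nonzero, so $\hat\xi_j$ and $\hat\xi_{-j}$ are both nonzero for some $j$. It follows that $q=0$.\hfill$\square$

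\def\refname{Bibliography}
\end{document}
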